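\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\algA{{\mathbf A}}
\newcommand\algS{{\mathbf S}}
\newcommand\A{{\mathbb A}}
\newcommand\F{{\mathbb F}}
\newcommand\compP{{\textsf{P}}}
\newcommand\compNP{{\textsf{NP}}}
\newcommand\compNC{{\textsf{NC}}}
\newcommand\compEXP{{\textsf{EXPTIME}}}
\DeclareMathOperator\SMP{SMP}
\DeclareMathOperator\Pol{Pol}
\DeclareMathOperator\End{End}
\DeclareMathOperator\spn{span}
\newcommand\SDmeet{$\operatorname{SD}(\wedge)$}

\begin{document}

\title{Subpower membership for algebras with few subpowers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite algebra $\algA$ has few subpowers if and only if its
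invariant relations can be defined by equations of bounded degree over prime
fields. It follows that whenever $\algA$ has few subpowers (e.g.~a Maltsev
term) and finitely many basic operations, its subpower membership problem is
in $\compP$, and even in $\compNC^2$. We also settle two questions of Kazda
about conservative structures.
\end{abstract}

\maketitle

\section{Introduction}

Universal algebra has supplied the constraint satisfaction problem (CSP) with
two general algorithms, and eventually with a complete
dichotomy~\cite{bulatov,zhuk}. The first algorithm is local consistency
checking~\cite{BK}. The second generalizes Gaussian elimination to algebras
with few subpowers, and stores large relations as short lists of
generators~\cite{BD,IMMVW}. Kazda~\cite{kazda} showed that the first one
suffices for binary 3-conservative structures with a Taylor polymorphism. His
proof starts by computing one generated relation: on a ``blue'' pair
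$\{a,b\}$, the triples $(a,a,b)$, $(a,b,a)$, $(b,a,a)$ generate the solution
set of a linear equation modulo~2.

Here we ask when all generated relations are solution sets of simple
equations. We show that the subpowers of a finite algebra are defined by
equations of bounded degree exactly when the algebra has few subpowers. The
main consequence concerns the \emph{subpower membership problem}, which asks
whether a given tuple lies in the relation generated by other given tuples.
Willard~\cite{willard} asked in 2007 whether this problem is in $\compP$ for
every finite Maltsev algebra, and Idziak, Markovi\'c, McKenzie, Valeriote and
Willard~\cite{IMMVW} asked the same for every algebra with few subpowers. We
answer both questions positively, by a logarithmic space reduction to linear
equations. At the end we return to conservative structures and answer the two
questions that close~\cite{kazda}.

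Subpower membership can be $\compEXP$-complete in general~\cite{kozik}. It was
known to be in $\compP$ for groups~\cite{FHL}, for algebras with a near
unanimity term~\cite{BP}, for nilpotent Maltsev algebras of prime power
size~\cite{mayr}, and for certain 2-nilpotent algebras~\cite{kompatscher}. The
closest general result we know of is due to Bulatov, Mayr and
Szendrei~\cite{BMS}: for algebras with few subpowers the problem is in
$\compNP$, and it is in $\compP$ if the algebra also generates a residually
small variety. Our proof draws on three earlier ideas. These are the critical
relations of Kearnes and Szendrei~\cite{KS}, the minimal sets of Hobby and
McKenzie~\cite{HM}, and the passage from reachable states to their linear
span, familiar from tree automata~\cite{seidl}.

\section{Preliminaries}

Let $\algA$ be a finite algebra with at least two elements. A \emph{subpower}
of $\algA$ is a subset of some $A^n$ that is closed under the operations of
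$\algA$, applied coordinatewise. A \emph{polynomial} of an algebra is obtained
from a term operation by fixing some of its arguments. A ternary operation $d$
is \emph{Maltsev} if $d(x,y,y)=d(y,y,x)=x$. Nilpotence is meant in the sense
of commutator theory~\cite{FM}.

If $\algA$ has finitely many basic operations, then $\SMP(\algA)$ is the
following problem: given $a_1,\dots,a_m,b\in A^n$, decide whether $b$ lies in
the subpower generated by $a_1,\dots,a_m$. The algebra is fixed, while $m$ and
$n$ vary.

We say that $\algA$ has \emph{few subpowers} if the number of its $n$-ary
subpowers is at most $2^{q(n)}$ for some polynomial $q$.

\begin{theorem}\label{thmEdge}
A finite algebra $\algA$ has few subpowers if and only if for some $k\geq 2$
it satisfies the following equivalent conditions:
\begin{enumerate}
\item $\algA$ has a \emph{$k$-edge term}, i.e.~a $(k+1)$-ary term $e$ with
\[
e(y,y,x,\dots,x)=e(y,x,y,x,\dots,x)=e(x,\dots,x,y,x,\dots,x)=x,
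\]
where the single $y$ may stand in any of the positions $4,\dots,k+1$;
\item $\algA$ has a \emph{$k$-parallelogram term}, i.e.~a $(k+3)$-ary term $P$
with
\begin{align*}
P(x,x,y,\;z,y,\dots,y)&=y,\\
P(y,x,x,\;y,\dots,y,z,y,\dots,y)&=y,
\end{align*}
where in the second identity $z$ may stand in any of the positions
$5,\dots,k+3$.
\end{enumerate}
In this case $\algA$ generates a congruence modular variety.
\end{theorem}

\begin{proof}
The equivalence of (1) and (2) is \cite[Theorem 3.5]{KS}. The rest is proved
in~\cite{BIMMVW}.
\end{proof}

These algebras are also known as algebras with a cube term. They include all
algebras with a Maltsev or a near unanimity term. They also include the
polymorphism algebras of 3-conservative structures whose pairs are all yellow
or blue in the sense of~\cite{kazda}. Indeed, Bulatov~\cite{bulatov-cons}
provides a polymorphism $g$ that is a majority on yellow pairs and a
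polymorphism $h$ that is a minority on blue pairs, each of them the first
projection on pairs of the other color. Then $h(g(x_2,x_3,x_4),x_1,x_3)$ is a
3-edge term.

Let $\F_p$ be the field with $p$ elements. A function $g:A^n\to\F_p$ has
\emph{degree at most $D$} if it is a sum of functions, each depending on at
most $D$ coordinates. It \emph{separates} $b\in A^n$ from $S\subset A^n$ if it
vanishes on $S$ and $g(b)\neq0$. A relation $S\subset A^n$ has \emph{degree at
most $D$} if every $b\in A^n\setminus S$ is separated from $S$ by a function
$A^n\to\F_p$ of degree at most $D$, for some prime $p\leq|A|$. The prime may
depend on $b$.

\section{Minimal sets and triangular algebras}

We will use a unary polynomial to move a given subpower to a place where
everything is governed by a single prime. The following statement collects
what we need from tame congruence theory.

\begin{theorem}[Hobby, McKenzie]\label{thmHM}
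Let $\algS$ be a finite algebra in a congruence modular variety, let $\beta$
cover $\alpha$ in its congruence lattice, and let
$(u,v)\in\beta\setminus\alpha$. Then $\algS$ has a unary polynomial $f$ such
that $(f(u),f(v))\notin\alpha$ and the set $U=f(S)$ satisfies one of the
following:
\begin{enumerate}
\item $|U|=2$;
\item $|U|$ is a prime power, $U$ is closed under a ternary polynomial $d$ of
$\algS$ that is Maltsev on $U$, and the algebra $(U,d)$ is nilpotent.
\end{enumerate}
\end{theorem}

\begin{proof}
All references are to~\cite{HM}. Let $U$ be an $(\alpha,\beta)$-minimal set.
Theorems 2.8 and 2.11 give $f$. By Theorem 8.5, the type of $(\alpha,\beta)$
is $\mathbf 2$, $\mathbf 3$ or $\mathbf 4$, and $U$ is equal to its body. In
types $\mathbf 3$ and $\mathbf 4$ the body has two elements (Lemma 4.17). In
type $\mathbf 2$ the algebra induced on the body is Maltsev, nilpotent, and of
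prime power size (Lemma 4.20, Theorem 4.31, Lemma 4.36 and Theorem 13.9). Its
reduct $(U,d)$ is then nilpotent too.
\end{proof}

A \emph{triangular algebra} of height $h\geq0$ over $\F_p$ is the set $\F_p^h$
with a Maltsev operation $d$ whose $j$-th coordinate has the form
\[
d(x,y,z)_j=x_j-y_j+z_j+c_j(x_{<j},y_{<j},z_{<j}).
\]
Here $x_{<j}=(x_1,\dots,x_{j-1})$ and $c_j$ is a function with values in
$\F_p$. The next fact is well known.

\begin{observation}\label{obsTriangular}
Let $d$ be Maltsev and let $(U,d)$ be nilpotent, of size a power of the prime
$p$. Then every homomorphic image of $(U,d)$ is isomorphic to a triangular
algebra over $\F_p$.
\end{observation}

\begin{proof}
The blocks of a congruence of a nilpotent Maltsev algebra have equal
size~\cite[Chapter 7]{FM}. So an image $(V,d)$ is nilpotent of size $p^h$. We
use induction on $h$, the case $h=0$ being trivial.

By the description of central extensions in~\cite[Proposition 7.1]{FM}, a
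nontrivial abelian group $Q$ acts freely on $V$ so that
\[
d(x+q,y+r,z+s)=d(x,y,z)+(q-r+s)\qquad\text{for all }q,r,s\in Q.
\]
Replace $Q$ by a subgroup of order $p$. Its orbits form a congruence $\gamma$.
Choosing a representative in each orbit identifies $V$ with
$V/\gamma\times\F_p$, and the displayed formula says that the last coordinate
of $d$ has the required form. Apply the induction hypothesis to $V/\gamma$.
\end{proof}

In the next proof we sift through the coordinates, as one does for permutation
groups~\cite{FHL}, and keep track of degrees. Related degree bounds have been
used to study free spectra~\cite{berman-blok,aichinger}. What matters for us
is that the bound does not depend on the number of factors.

\begin{proposition}\label{propEquations}
Let $X=U_1\times\dots\times U_n$ be a product of triangular algebras over
$\F_p$ of height at most $h$. Every nonempty subalgebra $U$ of $X$ is the set
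of common zeros of some polynomials over $\F_p$ of degree at most $(3p)^h$.
\end{proposition}

\begin{proof}
In this proof, a coordinate of $X$ means one of its $\F_p$-valued coordinates.
The $j$-th coordinates of all the factors form \emph{layer $j$}, and we write
$x^j$ for layer $j$ of $x\in X$. The identity $d(x,y,y)=x$ gives
$c_j(x_{<j},y_{<j},y_{<j})=0$ in each factor. Hence, if $y$ and $z$ agree in
all layers below $j$, then
\begin{equation}\label{eqLayer}
d(x,y,z)^i=x^i\ \text{ for }i<j,\qquad d(x,y,z)^j=x^j-y^j+z^j.
\end{equation}

Give the variables in layer $j$ the weight $w_j=(3p)^j$. Call a map $X\to X$
\emph{light} if for each $j$ its coordinates in layer $j$ are given by
polynomials of weighted degree at most $w_j$. Constant maps are light. If
$\varphi,\psi,\chi$ are light, then so is $d(\varphi,\psi,\chi)$, because each
$c_j$ is a polynomial of degree at most $p-1$ in each of its variables and
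\[
3(p-1)(w_1+\dots+w_{j-1})\leq w_j.
\]

List the coordinates of $X$ layer by layer, starting with layer 1. We will
construct light maps $\rho_t:X\to U$ such that for every $x\in U$ the tuples
$\rho_t(x)$ and $x$ agree in the first $t$ coordinates. Let $\rho_0$ be
constant. Suppose that we have $\rho_t$, and that the next coordinate $\xi$
lies in layer $j$. If any two members of $U$ that agree in the first $t$
coordinates also agree at $\xi$, put $\rho_{t+1}=\rho_t$.

Otherwise take $u,v\in U$ that agree in the first $t$ coordinates and differ
at $\xi$. Define $u_0,\dots,u_{p-1}\in U$ by $u_0=u$ and $u_{m+1}=d(u_m,u,v)$.
By~\eqref{eqLayer}, the tuple $u_m$ agrees with $u$ below layer $j$, and its
layer $j$ is $u^j+m(v^j-u^j)$. Put
\[
m(x)=\frac{x_\xi-\rho_t(x)_\xi}{v_\xi-u_\xi}\in\F_p,\qquad
\rho_{t+1}(x)=d\bigl(\rho_t(x),u,u_{m(x)}\bigr)\in U.
\]
By~\eqref{eqLayer} again, $\rho_{t+1}(x)$ agrees with $\rho_t(x)$ in the first
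$t$ coordinates and with $x$ at~$\xi$.

The function $m(x)$ has weighted degree at most $w_j$. The coordinates of
$u_{m(x)}$ are constant below layer $j$, affine in $m(x)$ in layer $j$, and
polynomials of degree at most $p-1$ in $m(x)$ above layer $j$. Since
$(p-1)w_j\leq w_{j+1}$, the map $x\mapsto u_{m(x)}$ is light. Therefore
$\rho_{t+1}$ is light.

The last map $\rho$ in this sequence sends $X$ into $U$ and fixes $U$
pointwise. So $U$ is defined by the equations $x_\xi-\rho(x)_\xi=0$, which
have degree at most $w_h$.
\end{proof}

\section{Main proof}

Fix a finite algebra $\algA$ with a $k$-parallelogram term $P$, a subpower
$S\subset A^n$, and a tuple $b\in A^n\setminus S$. We will separate $b$ from
$S$ by a function of degree at most
\[
D=\max(k,|A|^3).
\]

As in~\cite{KS}, we first make $S$ critical. Project $S$ and $b$ to a minimal
set of coordinates on which $b$ does not agree with any member of $S$. Then
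enlarge $S$ to a maximal subpower that omits $b$. A separating function for
the new pair gives one for the old pair. We may thus assume that
\begin{itemize}
\item for each $i$ there is $s^i\in S$ that differs from $b$ only in the
$i$-th coordinate, and
\item every subpower that properly contains $S$ contains $b$.
\end{itemize}
If $n\leq k$, the indicator function of $b$ over $\F_2$ does the job, so let
$n>k$.

Write $\algS$ for the algebra on $S$ and $\algA_i$ for its projection to the
$i$-th coordinate. The tuples $s^j$ with $j\neq i$ show that $b_i\in A_i$. A
polynomial $f$ of $\algS$ acts in the $i$-th coordinate as a polynomial $f_i$
of $\algA_i$. We can therefore apply $f$ to all of
$A_1\times\dots\times A_n$, and in particular to $b$.

Write $b=(b_1,b')$ and put
\begin{align*}
Z&=\{z:(z,b')\in S\},\\
\theta&=\{(y,z):(y,c),(z,c)\in S\text{ for some }c\in A^{n-1}\}.
\end{align*}
Then $s^1_1\in Z$ and $b_1\notin Z$. The relation $\theta$ is a reflexive and
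symmetric subalgebra of $\algA_1^2$, so its transitive closure
$\overline\theta$ is a congruence of $\algA_1$. The next two observations
are a form of the parallelogram property from~\cite{KS}.

\begin{observation}\label{obsFork}
There is no $z\in Z$ with $(z,b_1)\in\theta$.
\end{observation}

\begin{proof}
Otherwise $S$ contains $(z,b')$, $(z,c)$ and $(b_1,c)$ for some
$c=(c_2,\dots,c_n)$. So it contains
\[
P\bigl((z,b'),(z,c),(b_1,c),s^1,\dots,s^k\bigr).
\]
The first coordinate of this tuple is $P(z,z,b_1,s^1_1,b_1,\dots,b_1)=b_1$.
For $i>1$, its $i$-th coordinate is $P(b_i,c_i,c_i,s^1_i,\dots,s^k_i)$. Here
$s^j_i=b_i$ unless $j=i$, so the second parallelogram identity gives the value
$b_i$. Thus $b\in S$, a contradiction.
\end{proof}

\begin{observation}\label{obsBlocks}
We have $(s^1_1,b_1)\notin\overline\theta$.
\end{observation}

\begin{proof}
Otherwise there is $(y,z)\in\theta$ with $y\in Z$ and $z\notin Z$. By the
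maximality of $S$, the set $S\cup\{(z,b')\}$ generates $b$. Hence
$f((z,b'))=b$ for some unary polynomial $f$ of $\algS$. Now
$f((y,b'))=(f_1(y),b')$ lies in $S$, so $f_1(y)\in Z$. But
$(f_1(y),b_1)=(f_1(y),f_1(z))\in\theta$, contrary to
Observation~\ref{obsFork}.
\end{proof}

\begin{observation}\label{obsLocal}
There is a unary polynomial $f$ of $\algS$ such that $f(b)\notin S$ and
$U=f(S)$ satisfies (1) or (2) of Theorem~\ref{thmHM}.
\end{observation}

\begin{proof}
Pull $\overline\theta$ back to $\algS$ along the first projection. Since
$s^2_1=b_1$, the resulting congruence omits the pair $(s^1,s^2)$. Extend it to
a congruence $\alpha$ that is maximal with this property. The congruence
$\beta$ generated by $\alpha$ and $(s^1,s^2)$ then covers~$\alpha$.

Take $f$ from Theorem~\ref{thmHM}, applied to the pair $(s^1,s^2)$. From
$(f(s^1),f(s^2))\notin\alpha$ we get $(f_1(s^1_1),f_1(b_1))\notin\theta$. The
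tuples $f(s^1)$ and $f(b)$ agree outside the first coordinate, and
$f(s^1)\in S$. By the definition of $\theta$, we must have $f(b)\notin S$.
\end{proof}

We can now build the separating function. Let $U_i=f_i(A_i)$, which is the
$i$-th projection of $U$. Then
\[
f(b)\in(U_1\times\dots\times U_n)\setminus U.
\]
It is enough to find a function $q$ on $U_1\times\dots\times U_n$ that
separates $f(b)$ from $U$ and is a sum of functions of at most $D$ factors
each. Indeed, after extending each $f_i$ arbitrarily to a map $A\to U_i$, the
function $q(f_1(x_1),\dots,f_n(x_n))$ has degree at most $D$ and separates $b$
from $S$.

If $U=\{u,v\}$, choose one coordinate where $f(b)$ differs from $u$ and one
where it differs from $v$. Let $q$ be the $\F_2$-valued indicator of agreeing
with $f(b)$ in these coordinates.

In the other case, $|U|>1$ is a power of a prime $p$, and we have the Maltsev
operation $d$ on $U$. Being a polynomial of $\algS$, it acts coordinatewise.
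So $(U,d)$ is a subalgebra of the product of its homomorphic images
$(U_i,d_i)$. By Observation~\ref{obsTriangular}, these are triangular algebras
over $\F_p$. Their largest height $h$ satisfies $p\leq p^h\leq|A|$.
Proposition~\ref{propEquations} gives a polynomial $q$ that vanishes on $U$
but not at $f(b)$, of degree at most
\[
(3p)^h\leq p^{3h}\leq|A|^3.
\]
Each monomial of $q$ involves at most $D$ factors, as required.

This proves the main direction of the following characterization.

\begin{theorem}\label{thmDegree}
A finite algebra $\algA$ has few subpowers if and only if there is a number
$D$ such that all subpowers of $\algA$ have degree at most $D$. If $\algA$ has
a $k$-edge term, one can take $D=\max(k,|A|^3)$.
\end{theorem}

\begin{proof}
Only the ``if'' part remains. The functions $A^n\to\F_p$ of degree at most $D$
form a vector space of dimension at most $r=(n|A|)^D$, which has at most
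$p^{r^2}$ subspaces. A relation of degree at most $D$ is determined by the
subspaces of functions that vanish on it, one for each prime $p\leq|A|$. So
there are at most $|A|^{|A|r^2}$ such relations of arity $n$.
\end{proof}

\section{Deciding membership}

Assume now that $\algA$ has few subpowers and finitely many basic operations,
and take $D$ from Theorem~\ref{thmDegree}. We treat nullary operations as
extra generators. Let $S\subset A^n$ be generated by $a_1,\dots,a_m$.

For a prime $p\leq|A|$, let $E$ be the vector space over $\F_p$ with basis
$A^D$. Extend the basic operations of $\algA^D$ multilinearly to $E$. Let
$N=n^D$, and define $\nu_p:A^n\to E^N$ by letting the component of $\nu_p(x)$
indexed by $(i_1,\dots,i_D)$ be the basis vector $(x_{i_1},\dots,x_{i_D})$.
The functions $A^n\to\F_p$ of degree at most $D$ are exactly the linear
functions of $\nu_p(x)$. So Theorem~\ref{thmDegree} says that
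\begin{equation}\label{eqTest}
b\in S\iff\nu_p(b)\in\spn\nu_p(S)\text{ for all primes }p\leq|A|.
\end{equation}

The map $\nu_p$ commutes with the basic operations. By multilinearity,
$\spn\nu_p(S)$ is the least subspace of $E^N$ that contains
$\nu_p(a_1),\dots,\nu_p(a_m)$ and is closed under these operations. We can
compute it by applying the operations to a basis for as long as the dimension
grows. Since the dimension is at most $(n|A|)^D$, this already puts
$\SMP(\algA)$ in $\compP$. To get a parallel algorithm, we replace the
iteration by a bounded number of rounds.

\begin{proposition}\label{propSpan}
Fix a finite vector space $E$ over $\F_p$ with finitely many multilinear
operations of positive arity. Given a list $L_0$ of vectors in $E^N$, one can
compute in logarithmic space a list that spans the least subspace $W\supset
L_0$ closed under the operations.
\end{proposition}

\begin{proof}
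Let $\delta=\dim E$. For a list $L$, let $L^+$ consist of $L$ and all values
of the basic operations on members of $L$. A \emph{translation} is a map
$x\mapsto f(y_1,\dots,x,\dots,y_r)$, where $f$ is a basic operation and the
parameters $y_i$ lie in $W$. Let $M\subset\End(E)^N$ be the associative
$\F_p$-algebra with 1 generated by the translations, and let $J$ be its
Jacobson radical. Then $W$ is an $M$-module. Since $J$ acts nilpotently on
each of the $N$ copies of $E$, we have $J^\delta=0$.

We first find a list $G_0\subset M$ that has the same projection as $M$ to any
two of the $N$ components. Let $L'$ be obtained from $L_0$ by applying
$L\mapsto L^+$ a total of $2\delta$ times. On any two components, the
dimension of the span grows at each step until the span is closed under the
operations. So $\spn L'$ and $W$ have the same projection to these components.
By multilinearity, the projection of $M$ to them is generated by the
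translations with parameters in $L'$, and it has dimension at most
$2\delta^2$. We can therefore let $G_0$ consist of all linear combinations of
at most $2\delta^2$ products, each of at most $2\delta^2$ such translations.

Next we find a list $G\subset M$ with $\spn G+J=M$. Let $\Pi$ be the set of
homomorphisms obtained by projecting $M$ to one component and factoring the
image by a maximal two-sided ideal. Every maximal ideal of $M$ is the kernel
of some $\pi\in\Pi$, because it is prime and the kernels of the projections
intersect in zero. If $\pi,\pi'\in\Pi$ have different kernels, the Chinese
remainder theorem gives $x\in M$ with $\pi(x)=1$ and $\pi'(x)=0$. This
condition involves only two components, so we can find $x$ in $G_0$. Let
$x_{\pi,\pi'}$ be the first such member of $G_0$, or 1 if there is none. Put
\[
\varepsilon_\pi=\prod_{\pi'\in\Pi}x_{\pi,\pi'},\qquad
G=\{1\}\cup\{x\varepsilon_\pi:x\in G_0,\ \pi\in\Pi\},
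\]
with the product taken in any fixed order. The algebra $M/J$ is the product of
the simple quotients of $M$. The element $\varepsilon_\pi$ is 1 in the
quotient belonging to $\pi$ and 0 in the others. Hence $G$ spans $M$ modulo
$J$.

Now define $L_{i+1}=\{gy:g\in G,\ y\in L_i^+\}\subset W$. We claim that
\[
\spn L_i+J^iW=W\qquad\text{for all }i\geq 0.
\]
This is trivial for $i=0$. Assume it for $i$, and put $Y=\spn L_i$ and
$T=\spn L_i^+\cap J^iW$. Then $\spn L_i^+=Y+T$. The subspace $Y+MT$ is closed
under the operations. To see this, expand $f(y_1+t_1,\dots,y_r+t_r)$ with
$y_j\in Y$ and $t_j\in MT$. The summand $f(y_1,\dots,y_r)$ lies in $Y+T$, and
every other summand is a translation applied to a member of $MT$. As $Y$
contains $L_0$, we obtain
\[
W=Y+MT=Y+(\spn G)T+JT\subset\spn L_{i+1}+J^{i+1}W,
\]
which proves the claim. In particular, $L_\delta$ spans $W$.

The construction has a bounded number of stages. Each list is indexed by
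tuples of bounded length from earlier lists, and $|\Pi|=O(N)$. All entries,
including the long products $\varepsilon_\pi$, are computed one component at a
time in the fixed finite structures $E$ and $\End(E)$. So logarithmic space
suffices.
\end{proof}

Solvability of linear systems over $\F_p$ is in $\compNC^2$~\cite{mulmuley}.
Combining~\eqref{eqTest} with Proposition~\ref{propSpan}, we arrive at our
main result.

\begin{theorem}\label{thmSMP}
Let $\algA$ be a finite algebra with few subpowers and finitely many basic
operations. Then $\SMP(\algA)$ reduces in logarithmic space to the solvability
of one system of linear equations over $\F_p$ for each prime $p\leq|A|$. In
particular, $\SMP(\algA)$ is in $\compNC^2$, and hence in $\compP$.
\end{theorem}

By~\cite{BMS}, it follows that the compact representations used by the
algorithm of~\cite{IMMVW} can be computed in polynomial time from arbitrary
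generators. We also get a dichotomy. A \emph{strong linear Maltsev condition}
asks for terms satisfying a finite set of identities with at most one
operation symbol on each side.

\begin{corollary}[Dichotomy for subpower membership]
Let $\Sigma$ be a strong linear Maltsev condition that does not imply $x=y$.
If $\Sigma$ implies the existence of an edge term, then $\SMP(\algA)$ is in
$\compNC^2$ for every finite algebra $\algA$ of finite signature that
satisfies $\Sigma$. Otherwise $\SMP(\algA)$ is $\compEXP$-complete for some
such $\algA$.
\end{corollary}

\begin{proof}
The first part is Theorem~\ref{thmSMP}. The second is due to
Shriner~\cite{shriner}, building on~\cite{kozik}.
\end{proof}

Linear equations cannot be avoided in Theorem~\ref{thmSMP}, since for the
group $(\F_p,+)$ subpower membership is the problem of solving them. Note also
that an individual algebra can have an easy membership problem without having
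few subpowers. The semilattice $(\{0,1\},\wedge)$ is an example. Its subpower
$\{0,1\}^n\setminus\{(1,\dots,1)\}$ requires degree $n$, because only scalar
multiples of $x_1\cdots x_n$ vanish on it.

\section{Two questions about conservative structures}

A relational structure $\A$ is \emph{$k$-conservative} if all nonempty subsets
of size at most $k$ are among its relations. Kazda~\cite{kazda} proved that if
$\A$ is finite, is 3-conservative, has only unary and binary relations and
admits a Taylor operation, then $(A,\Pol(\A))$ generates a congruence meet
semidistributive (\SDmeet{}) variety. He asked whether this holds for infinite
structures, and whether it holds for 2-conservative digraphs. The answers are
yes and no, and the proofs are independent of the previous sections.

\begin{proposition}
Kazda's theorem holds for infinite structures.
\end{proposition}

\begin{proof}
The Taylor operation is not a projection on any pair $\{a,b\}$. By Post's
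classification of Boolean clones, some ternary polymorphism is not a
projection on $\{a,b\}$ either. By 3-conservativity, ternary polymorphisms
preserve all subsets of $A$, so they make each finite $F\subset A$ into a
conservative algebra. This algebra has a Taylor term. Otherwise one of its
subalgebras would have a two-element quotient with only projections~\cite{BJ},
and representatives of the two blocks would form a subalgebra isomorphic to
this quotient.

Thus the finite theorem applies to the structure induced on $F$, expanded by
all subsets of $F$. By~\cite[Theorem 1]{kazda}, this structure has
conservative weak near unanimity polymorphisms $u,v$ of arities 3 and 4 with
$u(y,x,x)=v(y,x,x,x)$. A conservative operation has finitely many possible
values at each tuple, so compactness yields such $u,v$ on all of $\A$. Their
identities imply \SDmeet{} for arbitrary algebras (see~\cite{KK} and the proof
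of~\cite[Theorem 1]{kazda}).
\end{proof}

\begin{proposition}
There is a finite 2-conservative digraph that admits a Taylor operation and
whose polymorphisms do not generate an \SDmeet{} variety.
\end{proposition}

\begin{proof}
We apply the construction of Bul\'in, Deli\'c, Jackson and Niven~\cite{BDJN}
to $R=\{r\in\F_2^3:r_1+r_2+r_3=0\}$. For $I\subset\{1,2,3\}$, obtain the
oriented path $Q_I$ from $m_0\to m_1\to\dots\to m_5$ by replacing the edge
$m_i\to m_{i+1}$ with a zigzag $m_i\to t_i\leftarrow b_i\to m_{i+1}$ for each
$i\in\{1,2,3\}\setminus I$. Put $m_i$ and $b_i$ on level $i$, and $t_i$ on
level $i+1$. For each $\sigma=(a,r)\in\F_2\times R$, connect $a$ to $r$ by a
copy $P_\sigma$ of $Q_I$, where $I=\{i:r_i=a\}$. Call the resulting digraph
$G$.

A homomorphism $Q_I\to G$ preserves levels, so it maps $Q_I$ onto a single
$P_\sigma$. Moreover, $Q_I$ maps onto $Q_{I'}$ exactly when $I\subset I'$, as
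one sees by folding zigzags and counting the edges between consecutive levels.
Hence $(x_1,x_2,x_3)\in R$ if and only if there is a vertex $r$ such that, for
each $i$, some homomorphism $Q_{\{i\}}\to G$ sends $m_0$ to $x_i$ and $m_5$ to
$r$. This is a primitive positive definition of $R$. So all polymorphisms of
$G$ restrict to linear maps on $\F_2$, and the variety is not \SDmeet{}.

We now define a ternary polymorphism $w$. If the arguments lie on three
different levels, return the first. If exactly two share a level, return the
remaining one. These cases are invariant along edges. For arguments on a
common level, we give for each $\sigma_1,\sigma_2,\sigma_3$ a map that
preserves levels and edges and sends such triples from
$P_{\sigma_1}\times P_{\sigma_2}\times P_{\sigma_3}$ to $P_\sigma$, where
$\sigma=\sigma_1+\sigma_2+\sigma_3$. On levels 0 and 5 these maps return the
sum of their arguments, so they fit together.

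If all three paths coincide, take the median along the path. It preserves
edges, since minimum and maximum along an oriented path do. If exactly two
paths coincide, return the argument from the remaining path. Suppose that all
three are different. For each $i$ at which $P_\sigma$ has a zigzag, some
$P_{\sigma_{j(i)}}$ has one too. Send a triple $(u_1,u_2,u_3)$ on level $\ell$
to
\begin{enumerate}
\item $t_{\ell-1}$ if $j(\ell-1)$ is defined and $u_{j(\ell-1)}=t_{\ell-1}$,
else
\item $b_\ell$ if $j(\ell)$ is defined and $u_{j(\ell)}=b_\ell$, else
\item $m_\ell$.
\end{enumerate}
The vertices $t_i$ are sinks and the vertices $b_i$ are sources. So a triple
of edges leaving level $\ell$ goes to the copy of its $j(\ell)$-th edge if
$j(\ell)$ is defined, and to $m_\ell\to m_{\ell+1}$ otherwise.

On every permutation of $(x,x,y)$, the operation $w$ returns $x$ if $x$ and
$y$ lie on the same level of the same path, and $y$ otherwise. So $w$ is a
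weak near unanimity operation, hence Taylor, and it preserves all subsets of
size at most two.
\end{proof}

\section{Closing remarks}

Theorem~\ref{thmDegree} gives a reason why an algebra has few subpowers: each
subpower is determined by a few subspaces of vector spaces of polynomial
dimension. The algorithm never has to find the edge term or the minimal sets,
which appear only in the proof of its correctness.

Finiteness of the signature is used in Theorem~\ref{thmSMP} but not in
Theorem~\ref{thmDegree}. We do not know whether membership stays in $\compP$
for a clone $\Pol(\A)$ with few subpowers that is not finitely generated. We
also do not know whether our equations can be turned into primitive positive
definitions of polynomial length, whose existence was conjectured by Bul\'in
and Kompatscher~\cite{short}.

\end{document}
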